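\documentclass[a4paper]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{mathtools}
\usepackage{hyperref}
\usepackage[a4paper,hmargin=2.5cm,vmargin=2.5cm]{geometry}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\BU}{\mathrm{BU}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ker}{\operatorname{Ker}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{An Oka principle for vector bundles on projective varieties}
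\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We study the space of all holomorphic structures on a smooth vector bundle of rank~\(r \ge n+2\)
over a smooth complex projective variety~\(X\) of dimension~\(n\).
We show that its weak homotopy type does not change when a holomorphic direct summand is added.
We deduce that this space is weakly contractible if~\(X\) is a projective space, a flag variety, a toric variety,
or any variety with a full exceptional collection.
For such~\(X\) the moduli stack of vector bundles of rank~\(r\) has the weak homotopy type of the space of continuous maps~\(X \to \mathrm{BU}(r)\).
This extends the theorem of Atiyah and Bott from curves to varieties of arbitrary dimension.
\end{abstract}

\section{Introduction}

A holomorphic structure on a smooth complex vector bundle~\(E\) over a complex manifold~\(X\)
is a Dolbeault operator~\(\dbar_E\) satisfying~\(\dbar_E^2 = 0\).
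These operators form a space~\(\cA(E)\), on which the group~\(\cG(E)\) of smooth automorphisms of~\(E\) acts,
and the quotient is the moduli stack of holomorphic bundles of the topological type of~\(E\).
So the space~\(\cA(E)\) measures the difference between the holomorphic and the topological theories of vector bundles.
It is nonempty when~\(E\) can be made holomorphic, and it is contractible when the two theories have the same families up to deformation.
The problem of comparing the two theories goes back to the work of Grauert~\cite{Grauert}, who proved that they agree on Stein manifolds.

For projective varieties the classical case is that of curves.
Here the equation~\(\dbar_E^2 = 0\) is vacuous, so~\(\cA(E)\) is an affine space.
Atiyah and Bott~\cite{AB} concluded that the stack of bundles of rank~\(r\)
has the homotopy type of the space~\(\Map(X,\BU(r))\) of continuous maps,
and based on this their computation of the cohomology of moduli spaces of stable bundles.

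In higher dimensions~\(\cA(E)\) is cut out by a quadratic equation, and even its nonemptiness is a classical problem, see~\cite[Chapter~I, \S6]{OSS}.
It was solved by Schwarzenberger~\cite{Schw} for surfaces,
by Atiyah and Rees~\cite{AR} for bundles of rank two on~\(\PP^3\),
and by B\u{a}nic\u{a} and Putinar~\cite{BP} for projective threefolds.
Higher homotopy groups have been studied mostly in two limits.
The first is the limit of large second Chern class on a surface, which is the subject of the Atiyah--Jones conjecture, see~\cite{Taubes,BHMM}.
The second is the limit of infinite rank.
It leads to the semi-topological K-theory of Friedlander and Walker~\cite{FW} and Cohen and Lima-Filho~\cite{CL},
which Gross~\cite{Gross} used to compute the rational cohomology of the stack of all perfect complexes on toric varieties, flag varieties, and some other varieties.

In this paper we show that no limit is needed.
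For a large class of varieties the theorem of Atiyah and Bott holds for each fixed rank~\(r \ge \dim X + 2\),
for all values of the Chern classes, and in all homotopical degrees.

Let~\(X\) be a smooth complex projective variety of dimension~\(n \ge 1\).
We endow~\(\cA(E)\) and~\(\cG(E)\) with the \(C^\infty\)~topology.
Direct sum with a holomorphic vector bundle~\(T\) defines an embedding
\begin{equation*}
\sigma_T \colon \cA(E) \to \cA(T \oplus E).
\end{equation*}
Our first result holds for every~\(X\).

\begin{theorem}
\label{thm:stab}
If~\(E\) has rank at least~\(n+2\), then~\(\sigma_T\) is a weak homotopy equivalence for every~\(T\).
\end{theorem}

In particular, all nonempty spaces~\(\cA(E)\) with~\(E\) of rank at least~\(n+2\) have the same weak homotopy type,
since~\(\cA(E)\) and~\(\cA(E')\) are both equivalent to~\(\cA(E \oplus E')\).
To identify it, we consider the following condition on the diagonal~\(\Delta \subset X \times X\):
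\begin{equation}
\label{eq:diagonal}
[\cO_\Delta] = \sum_i n_i \, [A_i \boxtimes B_i] \quad \text{in~\(K_0(X \times X)\)}
\end{equation}
for some integers~\(n_i\) and algebraic vector bundles~\(A_i\), \(B_i\) on~\(X\).
It holds if~\(X\) has a cellular decomposition or a full exceptional collection,
because in both cases~\(K_0(X \times X)\) is generated by exterior products.
Thus it holds for projective spaces, all flag varieties~\(G/P\), and all smooth projective toric varieties.

\begin{theorem}
\label{thm:main}
Assume that~\(X\) satisfies~\eqref{eq:diagonal}.
Then for every smooth complex vector bundle~\(E\) of rank at least~\(n+2\) the space~\(\cA(E)\) is nonempty and weakly contractible.
\end{theorem}

Following~\cite{AB}, by the homotopy type of the moduli stack of bundles of type~\(E\)
we mean the homotopy quotient of~\(\cA(E)\) by~\(\cG(E)\). We denote it by~\(\Bun_E(X)\).
Let~\(\mathbb{E}\) be the universal bundle on~\(X \times \Bun_E(X)\),
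and let~\(\Map_E(X,\BU(r))\) be the component of the mapping space that classifies~\(E\).

\begin{corollary}
\label{cor:stack}
Assume that~\(X\) satisfies~\eqref{eq:diagonal} and~\(E\) has rank~\(r \ge n+2\).
Then~\(\mathbb{E}\) induces a weak homotopy equivalence
\begin{equation*}
\Bun_E(X) \simeq \Map_E(X,\BU(r)).
\end{equation*}
The graded commutative algebra~\(H^\bullet(\Bun_E(X),\QQ)\) is freely generated by the slant products~\(c_i(\mathbb{E})/\gamma\),
where~\(1 \le i \le r\) and~\(\gamma\) runs through a homogeneous basis of~\(H_{<2i}(X,\QQ)\).
\end{corollary}

For instance, whatever the Chern classes of~\(E\) are, for~\(r \ge n+2\) we get
\begin{equation*}
H^\bullet(\Bun_E(\PP^n),\QQ) \cong \QQ\big[\,c_{i,j} \mid 1 \le i \le r,\ 0 \le j \le \min(n,i-1)\,\big],
\qquad \deg c_{i,j} = 2(i-j).
\end{equation*}
The stack includes all unstable bundles, and the proof uses them in an essential way.
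We do not know whether the bound~\(n+2\) can be lowered for~\(n \ge 2\), and we prove nothing about smaller ranks.

The proof of Theorem~\ref{thm:stab} amounts to removing a summand~\(\cO\) from a family of bundles.
By the h-principle of Aumonier~\cite{Aum}, which extends results of Segal~\cite{Segal} and Mostovoy~\cite{Most},
a smooth embedding of a very negative bundle into the family can be deformed to a holomorphic one, see Proposition~\ref{prop:lift}.
This does not apply to~\(\cO\), because the required negativity depends on the family.
To get around this, in Proposition~\ref{prop:t} we use Koszul syzygies to construct an arbitrarily negative bundle~\(R\)
with a nilpotent endomorphism~\(t\), such that the kernels of~\(t\) on the fibers are small and the cokernel of~\(t\) surjects onto~\(\cO\).
A bundle~\(F\) degenerates to the cokernel of any embedding of the form~\((t,\varphi) \colon R \to R \oplus F\),
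and this cokernel has the quotient~\(\cO\).
Degenerations of this form are due to Riedtmann~\cite{Ried} in the setting of modules over an algebra, see also~\cite{Zwara}.
Theorem~\ref{thm:stab} reduces Theorem~\ref{thm:main} to a statement in K-theory, which we prove in Section~\ref{sec:contr}.

\subsection*{Notation and conventions}

We fix a very ample line bundle~\(\cO(1)\) on~\(X\) and identify holomorphic and algebraic vector bundles.
A holomorphic bundle and its underlying smooth bundle are denoted by the same letter.
An \emph{embedding} of bundles is a map that is injective on every fiber.
A set of negative dimension is empty.
The letter~\(K\) stands for a finite polyhedron, and~\(I = [0,1]\).
We write~\(K_0\) for the algebraic Grothendieck group and~\(K^0\) for the topological one.

\section{Families of holomorphic structures}
\label{sec:families}

In this section we collect the analytic and topological tools.
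The only statement that is not standard is Proposition~\ref{prop:lift}.

\subsection{Families and their sections}

A \emph{smooth family} over~\(K\) is a vector bundle on~\(X \times K\) which, locally over~\(K\),
is identified with the pullback of a smooth bundle~\(E\) on~\(X\), the transition functions being continuous maps to~\(\cG(E)\).
It is a \emph{holomorphic family} if its members carry holomorphic structures given in these charts by continuous maps to~\(\cA(E)\).
Morphisms of families are smooth (respectively, holomorphic) along~\(X\) and depend continuously on the point of~\(K\) in the \(C^\infty\)~topology.
Kernels and cokernels of morphisms of constant rank are again families, since nearby subbundles are identified by orthogonal projection.

A \emph{trivialization} of a smooth family is an isomorphism with the constant family~\(E \times K\).
Trivializations are sections of a principal \(\cG(E)\)-bundle over~\(K\). Hence
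\begin{equation}
\label{eq:extend}
\text{a trivialization over a subpolyhedron which is a deformation retract of~\(K\) extends to~\(K\).}
\end{equation}
A holomorphic family with a smooth trivialization is the same as a continuous map~\(\theta \colon K \to \cA(E)\).
We write~\(E_k\) for the holomorphic bundle defined by~\(\theta(k)\).

Recall that a holomorphic bundle~\(V\) is \emph{\(d\)-jet ample} if~\(H^0(X,V)\) surjects onto~\(\bigoplus_i V/\mathfrak{m}_{x_i}^{\nu_i}V\)
for all distinct points~\(x_i\) and positive integers~\(\nu_i\) with~\(\sum \nu_i \le d+1\).
If~\(V\) is globally generated, then~\(V(d)\) is \(d\)-jet ample.

\begin{lemma}
\label{lem:sections}
Let~\(\theta \colon K \to \cA(E)\) be a continuous map.
\begin{enumerate}
\item[\textup{(a)}]
For every~\(d\) there is~\(m_0\) such that for all~\(m \ge m_0\) and~\(k \in K\)
the bundle~\(E_k(m)\) is \(d\)-jet ample and has no higher cohomology.
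\item[\textup{(b)}]
If the bundles~\(E_k\) have no higher cohomology, then there are projectors~\(\Pi_k\) of~\(C^\infty(X,E)\) onto~\(H^0(X,E_k)\)
such that~\(\Pi_k(v)\) is continuous in~\((k,v)\).
In particular, the spaces~\(H^0(X,E_k)\) form a vector bundle on~\(K\).
\end{enumerate}
\end{lemma}

\begin{proof}
Fix Hermitian metrics on~\(X\) and~\(E\).
The Dolbeault Laplacian~\(\Box_k^q\) on \((0,q)\)-forms depends continuously on~\(k\) as an operator between Sobolev spaces,
and it is invertible if and only if~\(H^q(X,E_k) = 0\).
So this vanishing is an open condition on~\(k\), and where it holds the inverse is continuous.
For~(b) we take
\begin{equation*}
\Pi_k = \id - \dbar_k^* \, (\Box_k^1)^{-1} \, \dbar_k.
\end{equation*}
It also follows that Castelnuovo--Mumford \(m\)-regularity of~\(E_k\) is an open condition.
By compactness all~\(E_k\) are \(m_1\)-regular for some~\(m_1\), and~(a) holds with~\(m_0 = m_1 + d\).
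\end{proof}

Covering~\(K\) by finitely many small subpolyhedra, we can apply the lemma to any holomorphic family.

\subsection{Holomorphic embeddings}

We need two results from the literature.
The first is the case of jets of order zero in the main theorem of~\cite{Aum}.

\begin{theorem}[Aumonier]
\label{thm:aumonier}
Let~\(V\) be a \(d\)-jet ample vector bundle on~\(X\),
and let~\(Z\) be a closed algebraic subset of codimension at least~\(n+1\) in its total space.
Then the inclusion of the space of holomorphic sections of~\(V\) avoiding~\(Z\) into the space of continuous sections avoiding~\(Z\)
induces an isomorphism on integral homology in degrees less than~\(d\).
\end{theorem}

A map~\(Y \to B\) is a \emph{Serre microfibration} if for every homotopy~\(D^q \times I \to B\)
any lift of its restriction to~\(D^q \times \{0\}\) extends to~\(D^q \times [0,\delta]\) for some~\(\delta > 0\).
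The second result is~\cite[Proposition~2.6]{GRW}, which refines a lemma of Weiss~\cite{Weiss}.

\begin{theorem}[Weiss, Galatius--Randal-Williams]
\label{thm:micro}
A Serre microfibration all of whose fibers are \(q\)-connected is a \((q+1)\)-connected map.
\end{theorem}

Let~\(\psi \colon P \to Q\) be a morphism of holomorphic bundles, not necessarily of constant rank.
We say that~\(\psi\) is \emph{\(e\)-admissible} if
\begin{equation}
\label{eq:admissible}
\dim \{ x \in X \mid \dim \Ker \psi(x) \ge j \} \le e - j - 1 \qquad \text{for all~\(j \ge 1\).}
\end{equation}
For a smooth bundle~\(F\) we denote by~\(\Gamma(\psi,F)\) the space of smooth maps~\(\varphi \colon P \to F\) such that
\begin{equation*}
(\psi,\varphi) \colon P \to Q \oplus F
\end{equation*}
is an embedding.
In other words, \(\Gamma(\psi,F)\) consists of the smooth sections of~\(P^\vee \otimes F\) that avoid the closed subset
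\begin{equation*}
Z = \{ (x,\varphi_x) \mid \text{\(\varphi_x \colon P_x \to F_x\) is not injective on~\(\Ker \psi(x)\)} \}.
\end{equation*}

\begin{lemma}
\label{lem:codim}
If~\(\psi\) is \(e\)-admissible and~\(F\) has rank~\(e\), then~\(Z\) has complex codimension at least~\(n+2\),
and~\(\Gamma(\psi,F)\) is nonempty, connected and simply connected.
\end{lemma}

\begin{proof}
In a local trivialization of~\(F\) the set~\(Z\) is complex analytic.
The locus in~\(X\) where~\(\dim \Ker \psi(x) = j \ge 1\) is empty for~\(j \ge e\), and has codimension at least~\(n+1-e+j\) otherwise.
Over this locus the fibers of~\(Z\) have codimension~\(e-j+1\). The sum of these two numbers is~\(n+2\).
By transversality a general family of sections with at most three real parameters avoids~\(Z\), which gives the second claim.
\end{proof}

Fix~\(\varphi^0 \in \Gamma(\psi,F)\).
A \emph{\((\psi,\varphi^0)\)-lift} of a map~\(\theta \colon K \to \cA(F)\) is a continuous map
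\begin{equation*}
K \times I \to \Gamma(\psi,F), \qquad (k,u) \mapsto \varphi_{k,u},
\end{equation*}
such that~\(\varphi_{k,0} = \varphi^0\) and~\(\varphi_{k,1} \colon P \to F_k\) is holomorphic for all~\(k\).

\begin{proposition}
\label{prop:lift}
Let~\(\psi \colon P \to Q\) be \(e\)-admissible, let~\(F\) have rank~\(e\), and let~\(\theta \colon K \to \cA(F)\) be continuous.
Assume that all bundles~\(P^\vee \otimes F_k\) have no higher cohomology and are \(d\)-jet ample, where~\(d \ge \dim K + 3\).
Suppose that a \((\psi,\varphi^0)\)-lift of~\(\theta\) is given over a subpolyhedron~\(K' \subset K\), possibly empty.
Then there is a map~\(h \colon K \to K\), homotopic to the identity relative to~\(K'\),
such that the given lift extends to a \((\psi,\varphi^0)\)-lift of~\(\theta \circ h\).
\end{proposition}

\begin{proof}
Write~\(\Gamma = \Gamma(\psi,F)\), and let~\(\Gamma_k \subset \Gamma\) be the subspace of holomorphic maps~\(P \to F_k\).
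Let~\(Y\) be the space of pairs consisting of a point~\(k \in K\) and a path~\((\varphi_u)_{u \in I}\) in~\(\Gamma\) from~\(\varphi^0\) to a point of~\(\Gamma_k\).
A lift of~\(\theta \circ h\) is the same as a map~\(K \to Y\) covering~\(h\).

The projection~\(Y \to K\) is a Serre microfibration.
Indeed, let~\(\Pi_k\) be the projectors of Lemma~\ref{lem:sections} for~\(P^\vee \otimes F\).
If~\(k\) moves along a path~\(k(\tau)\), we move the path~\(\varphi_u\) by the formula
\begin{equation*}
\varphi_u + u \big( \Pi_{k(\tau)} \varphi_1 - \varphi_1 \big).
\end{equation*}
It has the required endpoints.
Since~\(\Gamma\) is open, it stays in~\(\Gamma\) for small~\(\tau\), uniformly in compact families.

The fiber of~\(Y\) over~\(k\) is the homotopy fiber of the inclusion~\(\Gamma_k \subset \Gamma\).
The bundle~\(P^\vee \otimes F_k\) is globally generated and~\(Z\) has codimension at least~\(n+2\),
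so the holomorphic sections that meet~\(Z\) form a closed algebraic subset of codimension at least~\(2\).
Hence~\(\Gamma_k\) is simply connected, and so is~\(\Gamma\) by Lemma~\ref{lem:codim}.
By smooth approximation~\(\Gamma\) is weakly equivalent to the space of continuous sections avoiding~\(Z\).
Now Theorem~\ref{thm:aumonier} and the Whitehead theorem show that the inclusion~\(\Gamma_k \subset \Gamma\) is \((d-1)\)-connected.

Thus the fibers of~\(Y \to K\) are \((d-2)\)-connected, and by Theorem~\ref{thm:micro} this map is \((d-1)\)-connected.
As~\(\dim K \le d-1\), the given section over~\(K'\) extends to a map~\(K \to Y\)
whose projection to~\(K\) is homotopic to the identity relative to~\(K'\).
\end{proof}

\section{Removing a direct summand}
\label{sec:stab}

In this section we prove Theorem~\ref{thm:stab}.
We first construct the morphisms to which Proposition~\ref{prop:lift} will be applied.

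\subsection{A nilpotent endomorphism}

Fix an integer~\(c \ge 1\) and set~\(c_i = 2^i c\) for~\(0 \le i \le n\).
Choose general sections~\(f_i \in H^0(X,\cO(c_i))\).
They have no common zeros, so~\(X\) is the disjoint union of the locally closed subsets
\begin{equation*}
S_j = \{ f_0 = \dots = f_{j-1} = 0,\ f_j \ne 0 \}, \qquad \dim S_j \le n-j, \qquad 0 \le j \le n.
\end{equation*}
Consider the exact sequence of vector bundles
\begin{equation}
\label{eq:def-r}
0 \to R' \to R \xrightarrow{\ f\ } \cO \to 0,
\qquad
R = \bigoplus_{i=0}^n \cO(-c_i) \, e_i,
\qquad
f(e_i) = f_i.
\end{equation}
Let~\(\pi \colon R \to R\) be the projector onto the summand~\(\cO(-c_0) \, e_0\), and set~\(\chi = f \circ \pi \colon R \to \cO\).
For any collection of sections~\(g_{iab} \in H^0(X,\cO(c_i - c_a - c_b))\), where~\(0 \le a < b < i \le n\), the formula
\begin{equation}
\label{eq:def-t}
t(e_i) = \sum_{a < b < i} g_{iab} \, (f_a e_b - f_b e_a)
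\end{equation}
defines a morphism~\(t \colon R \to R'\).
As an endomorphism of~\(R\) it is strictly triangular.

\begin{proposition}
\label{prop:t}
Let the sections~\(g_{iab}\) be general. Then for every~\(r \ge n+2\) the morphism~\((t,\chi) \colon R \to R' \oplus \cO\) is \(r\)-admissible,
and the morphism~\(t \colon R \to R'\) is \((r+1)\)-admissible.
\end{proposition}

\begin{proof}
Fix a point~\(x \in S_j\) and put~\(j' = \max(j,1)\).
The columns~\(t(e_i)(x)\) with~\(i \le j'\) vanish:
for~\(i \le 1\) the sum in~\eqref{eq:def-t} is empty, and for~\(i \le j\) all its terms vanish at~\(x\).

Let~\(i > j'\). Since~\(f_j(x) \ne 0\), the Koszul syzygies in~\eqref{eq:def-t} span at~\(x\)
the kernel of~\(f(x)\) on~\(\langle e_0,\dots,e_{i-1} \rangle\), which has dimension~\(i-1\).
The line bundles~\(\cO(c_i - c_a - c_b)\) are globally generated.
So, as the~\(g_{iab}\) vary, the \(i\)-th column ranges over this whole space, independently of the other columns.
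The preceding columns span a space of dimension at most~\(i-1-j' \le i-2\).
Hence, whatever they are, lying in their span is a condition of positive codimension on the \(i\)-th column.

The number~\(\dim \Ker t(x)\) equals the number of columns that lie in the span of the preceding ones.
Therefore, for~\(l \ge 0\) the inequality~\(\dim \Ker t(x) \ge j'+1+l\) is a condition of codimension at least~\(l\) on the collection~\((g_{iab})\).
Letting~\(x\) vary in~\(S_j\) and counting dimensions, we obtain for a general collection
\begin{equation*}
\dim \{ x \in S_j \mid \dim \Ker t(x) \ge j'+1+l \} \le n-j-l.
\end{equation*}

On~\(S_0\) the map~\(\chi\) does not vanish on the vector~\(e_0 \in \Ker t(x)\),
so the kernel of~\((t,\chi)(x)\) is a hyperplane in~\(\Ker t(x)\).
On~\(S_j\) with~\(j \ge 1\) we have~\(\chi(x) = 0\), and the two kernels coincide.
In both cases the locus in~\(S_j\) where~\(\dim \Ker (t,\chi)(x) \ge j+1+l\) has dimension at most~\(n-j-l\).
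This is also trivially true for~\(l < 0\). Hence for all~\(q \ge 1\)
\begin{equation*}
\dim \{ x \in X \mid \dim \Ker (t,\chi)(x) \ge q \} \le n+1-q \le r-q-1,
\end{equation*}
which is the first claim.
The second follows from it, since~\(\dim \Ker t(x) \le \dim \Ker (t,\chi)(x) + 1\).
\end{proof}

From now on we fix such a morphism~\(t\).
The next lemma shows that~\((t,0)\) and~\((t,\chi)\) are limits of isomorphisms.

\begin{lemma}
\label{lem:limit}
There are a continuous path~\((\dbar_s)_{s \in I}\) in~\(\cA(R' \oplus \cO)\) and a continuous family of smooth maps
\begin{equation*}
\psi_{\varepsilon,s} \colon R \to R' \oplus \cO, \qquad (\varepsilon,s) \in I^2,
\end{equation*}
such that~\(\dbar_0\) is the direct sum structure, \(\psi_{\varepsilon,s}\) is holomorphic with respect to~\(\dbar_s\),
\(\psi_{\varepsilon,0} = (t,\varepsilon\chi)\), and~\(\psi_{\varepsilon,s}\) is an isomorphism for~\(s > 0\).
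\end{lemma}

\begin{proof}
Choose a smooth projection~\(p \colon R \to R'\).
For~\(s > 0\) transport the holomorphic structure of~\(R\) by the smooth isomorphism~\((sp,f) \colon R \to R' \oplus \cO\).
The result is
\begin{equation*}
\dbar_s = \begin{pmatrix} \dbar_{R'} & s\beta \\ 0 & \dbar_{\cO} \end{pmatrix},
\end{equation*}
where the form~\(\beta\) represents the extension~\eqref{eq:def-r}. This path extends to~\(s = 0\) as required.

For~\(s > 0\) the holomorphic endomorphism~\(s^{-1}t + \varepsilon\pi + s \cdot \id\) of~\(R\) is triangular with positive constants on the diagonal, so it is invertible.
Using~\(p \circ t = t\) and~\(f \circ t = 0\), we compute
\begin{equation*}
\psi_{\varepsilon,s} \coloneqq (sp,f) \circ (s^{-1}t + \varepsilon\pi + s \cdot \id)
= (t + s\varepsilon \, p \circ \pi + s^2 p,\ \varepsilon\chi + sf).
\end{equation*}
The right side extends to~\(s = 0\), where it equals~\((t,\varepsilon\chi)\).
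\end{proof}

\subsection{The stabilization map}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:stab}} for~\(T = \cO\)]
Let~\(r \ge n+2\) be the rank of~\(E\). We regard~\(\cA(E)\) as a subspace of~\(\cA(\cO \oplus E)\).
Let~\((K,K') = (D^q,S^{q-1})\), where~\(q \ge 0\) and~\(S^{-1} = \varnothing\).
It is enough to show that every map of pairs
\begin{equation*}
\Theta \colon (K,K') \to (\cA(\cO \oplus E),\cA(E))
\end{equation*}
is homotopic, as a map of pairs, to a map with values in~\(\cA(E)\).

\smallskip
\emph{Step 1: lifts.}
Choose the integer~\(c\) so large that the bundles~\(R^\vee \otimes (\cO \oplus E)_k\), \(k \in K\),
are \((q+3)\)-jet ample and have no higher cohomology. This is possible by Lemma~\ref{lem:sections}.
The same then holds for their direct summands~\(R^\vee \otimes E_k\), \(k \in K'\).
By Proposition~\ref{prop:t} and Lemma~\ref{lem:codim} there is a smooth map~\(\varphi^0 \colon R \to E\)
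such that~\((t,\chi,\varphi^0) \colon R \to R' \oplus \cO \oplus E\) is an embedding.

Apply Proposition~\ref{prop:lift} to the morphism~\((t,\chi)\) and the map~\(\Theta\vert_{K'} \colon K' \to \cA(E)\).
After composing~\(\Theta\) with a self-map of the pair~\((K,K')\) homotopic to the identity,
we get a \(((t,\chi),\varphi^0)\)-lift
\begin{equation*}
\varphi_{k,u} \colon R \to E, \qquad k \in K',\ u \in I.
\end{equation*}
The maps~\((\chi,\varphi_{k,u}) \colon R \to \cO \oplus E\) form a \((t,(\chi,\varphi^0))\)-lift of~\(\Theta\) over~\(K'\).
Now apply Proposition~\ref{prop:lift} to the morphism~\(t\).
After a further homotopy of~\(\Theta\) relative to~\(K'\), this lift extends to a lift
\begin{equation*}
\Phi_{k,u} \colon R \to \cO \oplus E, \qquad k \in K,\ u \in I.
\end{equation*}

Attach a collar to the disc: let~\(K^+ \subset K \times I\) consist of the pairs~\((k,\varepsilon)\) with~\(\varepsilon = 0\) or~\(k \in K'\).
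This is a disc with boundary~\(K' \times \{1\}\).
Extend~\(\Theta\) and~\(\Phi\) from~\(K = K \times \{0\}\) to~\(K^+\) by setting, for~\(k \in K'\),
\begin{equation*}
\Theta(k,\varepsilon) = \Theta(k),
\qquad
\Phi_{k,\varepsilon,u} = ((1-\varepsilon)\chi,\varphi_{k,u}).
\end{equation*}
It suffices to deform the extended map~\(\Theta\) into~\(\cA(E)\) as a map of pairs.

\smallskip
\emph{Step 2: a family of cokernels.}
For~\((k,\varepsilon,s,u) \in K^+ \times I \times I\) consider the map
\begin{equation}
\label{eq:big-map}
(\psi_{\varepsilon,s},\Phi_{k,\varepsilon,u}) \colon R \to (R' \oplus \cO) \oplus (\cO \oplus E).
\end{equation}
It is an embedding. For~\(s > 0\) this follows from Lemma~\ref{lem:limit}.
For~\(s = 0\) the map equals
\begin{equation}
\label{eq:s-zero}
(t,0,\Phi_{k,u}) \quad \text{if~\(\varepsilon = 0\),}
\qquad
(t,\varepsilon\chi,(1-\varepsilon)\chi,\varphi_{k,u}) \quad \text{if~\(k \in K'\),}
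\end{equation}
and both are embeddings by the definition of a lift.
So the cokernels of~\eqref{eq:big-map} form a smooth family~\(C\) of rank~\(r+1\).
It has the following four properties.

\begin{enumerate}
\item[(i)]
Over~\(\{u = 1\}\) the family~\(C\) is holomorphic,
because~\eqref{eq:big-map} is holomorphic there with respect to~\(\dbar_s \oplus \Theta(k)\).

\item[(ii)]
Over~\(\{s = 1\}\) the inclusion of the second summand gives a trivialization~\(\cO \oplus E \to C\), which we call canonical.
Over~\(\{s = u = 1\}\) it identifies the holomorphic structure of~\(C\) with~\(\Theta\).

\item[(iii)]
Over~\(\{u = 0\}\) the family~\(C\) is pulled back from the square~\(I^2\) with coordinates~\((\varepsilon,s)\).
Indeed, there~\eqref{eq:big-map} equals~\((\psi_{\varepsilon,s},(1-\varepsilon)\chi,\varphi^0)\),
and this is an embedding for all~\((\varepsilon,s) \in I^2\).

\item[(iv)]
Let~\(A = \{s = 0\} \cup \{\varepsilon = 1\} \subset K^+ \times I\).
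Over~\(A \times I\) there is a splitting~\(C = \cO \oplus C'\), which is holomorphic for~\(u = 1\).
\end{enumerate}

To see~(iv), split the middle summand~\(\cO \oplus \cO\) of the target of~\eqref{eq:big-map}
into the trivial line bundles spanned by the constant vectors
\begin{equation*}
v_\varepsilon = (\varepsilon-1,\varepsilon), \qquad w_\varepsilon = (\varepsilon,1-\varepsilon).
\end{equation*}
The target becomes~\(\cO v_\varepsilon \oplus (R' \oplus \cO w_\varepsilon \oplus E)\).
The image of~\(R\) lies in the second summand: for~\(s = 0\) by~\eqref{eq:s-zero},
and for~\(\varepsilon = 1\) because the first component of~\(\Phi_{k,1,u}\) is zero.
This decomposition is holomorphic with respect to~\(\dbar_s \oplus \Theta(k)\) at every point of~\(A\).
Indeed, if~\(s = \varepsilon = 0\), it splits off the first copy of~\(\cO\), and~\(\dbar_0\) is a direct sum.
If~\(\varepsilon = 1\), it splits off the second copy, and~\(\Theta(k)\) is a direct sum because~\(k \in K'\).
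If~\(s = 0\) and~\(k \in K'\), both structures are direct sums.
This proves~(iv).

The same formula splits the family on the square from~(iii) along its sides~\(s = 0\) and~\(\varepsilon = 1\).
Since~\(v_1 = (0,1)\), the canonical trivialization respects the splitting where~\(s = \varepsilon = 1\).
Here and below this means that it is the sum of the identity of~\(\cO\) and an isomorphism~\(E \to C'\).

\smallskip
\emph{Step 3: a trivialization.}
We construct a trivialization of~\(C\) that is canonical over~\(\{s = 1\}\) and respects the splitting over~\(A \times I\).
All extensions below are provided by~\eqref{eq:extend}.

Start with the family on the square. Take the canonical trivialization on the side~\(s = 1\).
Extend the resulting trivialization of~\(C'\) from the corner~\(s = \varepsilon = 1\) along the sides~\(\varepsilon = 1\) and~\(s = 0\).
This trivializes the family on three sides, and we extend the trivialization to the square.
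Pulling back, we get a trivialization over~\(\{u = 0\}\) with the required properties.

Next, the family~\(C'\) is now trivialized over~\((A \times \{0\}) \cup ((A \cap \{s = 1\}) \times I)\),
where on the second set we use the canonical trivialization.
This is a deformation retract of~\(A \times I\), so we extend the trivialization of~\(C'\) to~\(A \times I\).
At this point~\(C\) is trivialized over
\begin{equation*}
\{u = 0\} \cup \big( (A \cup \{s = 1\}) \times I \big).
\end{equation*}
This is a deformation retract of~\(K^+ \times I \times I\), and we extend the trivialization once more.

Finally, restrict to~\(\{u = 1\}\). By~(i) we obtain a continuous map
\begin{equation*}
H \colon K^+ \times I \to \cA(\cO \oplus E).
\end{equation*}
By~(ii) it equals~\(\Theta\) for~\(s = 1\), and by~(iv) it takes~\(A\) to~\(\cA(E)\).
So~\(H\) is a homotopy of maps of pairs from~\(\Theta\) to a map with values in~\(\cA(E)\).
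\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:stab}} for arbitrary~\(T\)]
Tensoring with a holomorphic line bundle~\(L\) identifies~\(\cA(E)\) with~\(\cA(E \otimes L)\).
So the theorem holds when~\(T\) is a line bundle, and hence when it is a direct sum of line bundles.
In general, choose an exact sequence
\begin{equation*}
0 \to T' \to \cO(-m)^{\oplus N} \to T \to 0.
\end{equation*}
Scaling the extension form as in Lemma~\ref{lem:limit} connects the holomorphic structures of~\(T' \oplus T\) and~\(\cO(-m)^{\oplus N}\).
Therefore, in the chain
\begin{equation*}
\cA(E) \xrightarrow{\ \sigma_T\ } \cA(T \oplus E) \xrightarrow{\ \sigma_{T'}\ } \cA(T' \oplus T \oplus E)
\xrightarrow{\ \sigma_T\ } \cA(T \oplus T' \oplus T \oplus E)
\end{equation*}
both compositions of two consecutive maps are weak equivalences. Hence so are all three maps.
\end{proof}

\section{Contractibility}
\label{sec:contr}

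In this section we assume~\eqref{eq:diagonal} and prove Theorem~\ref{thm:main}.
By Theorem~\ref{thm:stab} we may add direct summands freely, so the question belongs to K-theory.

\subsection{The Grothendieck group of families}

Two holomorphic families over~\(K\) are \emph{concordant} if they are isomorphic to the restrictions
of a holomorphic family over~\(K \times I\) to its two ends.
Let~\(\cK(K)\) be the group completion of the monoid of concordance classes under direct sum.

An extension of holomorphic families is concordant to the direct sum: choose a smooth splitting and scale the extension form.
In particular, exterior products~\(B \boxtimes V\) of holomorphic bundles on~\(X\) and topological bundles on~\(K\) define a bilinear map
\begin{equation*}
K_0(X) \times K^0(K) \to \cK(K).
\end{equation*}

\begin{lemma}
\label{lem:complement}
For every holomorphic family~\(\cF\) there is a holomorphic family~\(\cF'\)
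such that~\(\cF \oplus \cF'\) is concordant to a constant family~\(\cO(-m)^{\oplus N}\).
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:sections}, for~\(m \gg 0\) the spaces~\(H^0(X,\cF_k(m))\) form a vector bundle~\(V\) on~\(K\),
and the evaluation map~\(\cO(-m) \boxtimes V \to \cF\) is surjective.
Write~\(V\) as a quotient of a trivial bundle and let~\(\cF'\) be the kernel of the resulting surjection~\(\cO(-m)^{\oplus N} \to \cF\).
\end{proof}

The next statement is a variant of the comparison theorems for semi-topological K-theory, cf.~\cite{FW,CL}.
We prove it in the form in which we use it.

\begin{proposition}
\label{prop:k-theory}
The forgetful homomorphism~\(\cK(K) \to K^0(X \times K)\) is an isomorphism.
\end{proposition}

\begin{proof}
First we show that~\(\cK(K)\) is generated by exterior products.
Choose a finite resolution of~\(\cO_\Delta\) by vector bundles on~\(X \times X\).
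After replacing~\([\cO_\Delta]\) by the alternating sum of its terms,
the equality~\eqref{eq:diagonal} is a consequence of finitely many short exact sequences of vector bundles.

Let~\(\cF\) be a holomorphic family. By Lemma~\ref{lem:sections} we can choose~\(m\) such that,
for each of the finitely many bundles~\(G\) involved, the bundles~\(G\vert_{X \times \{y\}} \otimes \cF_k(m)\)
have no higher cohomology for all~\((y,k) \in X \times K\).
Then
\begin{equation*}
(\mathrm{pr}_2)_* \big( G \otimes \mathrm{pr}_1^* \cF_k(m) \big), \qquad k \in K,
\end{equation*}
are vector bundles on~\(X\).
They form a holomorphic family, because the projectors of Lemma~\ref{lem:sections} are smooth in~\(y\), with all derivatives continuous in~\(k\).
This operation preserves our short exact sequences.
It takes the resolution of~\(\cO_\Delta\) to a resolution of~\(\cF(m)\),
and it takes~\(A_i \boxtimes B_i\) to~\(B_i \boxtimes V_i\), where~\(V_i\) is the bundle on~\(K\) with fibers~\(H^0(X,A_i \otimes \cF_k(m))\).
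Twisting back, we get
\begin{equation*}
[\cF] = \sum_i n_i \, [B_i(-m) \boxtimes V_i] \quad \text{in~\(\cK(K)\).}
\end{equation*}

Now let~\(p_! \colon K^0(X \times K) \to K^0(K)\) be the Gysin map of the projection, and define
\begin{equation*}
\Psi \colon K^0(X \times K) \to \cK(K),
\qquad
\Psi(\xi) = \sum_i n_i \, [B_i] \boxtimes p_!([A_i] \cdot \xi).
\end{equation*}
By~\cite{AH} the topological class of~\(\cO_\Delta\) is the image of~\(1\) under the Gysin map of the diagonal embedding.
So, by~\eqref{eq:diagonal} and the projection formula, the topological class of~\(\Psi(\xi)\) is~\(\xi\).
Conversely, by the Riemann--Roch theorem~\(\Psi\) takes the topological class of~\(B \boxtimes V\) to
\begin{equation*}
\Big( \sum_i n_i \, \chi(X,A_i \otimes B) \, [B_i] \Big) \boxtimes [V],
\end{equation*}
where~\(\chi(X,-)\) is the Euler characteristic.
By~\eqref{eq:diagonal} the sum in parentheses equals~\([B]\) in~\(K_0(X)\).
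Since exterior products generate~\(\cK(K)\), the map~\(\Psi\) is inverse to the forgetful homomorphism.
\end{proof}

\subsection{Spheres of holomorphic structures}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
Surjectivity in Proposition~\ref{prop:k-theory} and Lemma~\ref{lem:complement} give the following.
For every smooth family~\(\cE\) there is a holomorphic bundle~\(T\) on~\(X\)
such that~\(T \oplus \cE\) is topologically isomorphic to a holomorphic family.
Approximating this isomorphism by one that is smooth along~\(X\), we see that
\begin{equation}
\label{eq:stable-structure}
\text{the smooth family~\(T \oplus \cE\) admits the structure of a holomorphic family.}
\end{equation}
Taking for~\(K\) a point, we find that~\(\cA(T \oplus E)\) is nonempty for some~\(T\).
By Theorem~\ref{thm:stab} so is~\(\cA(E)\).

It remains to show that every map~\(\theta \colon S^q \to \cA(E)\), \(q \ge 0\), is homotopic to a constant map.
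By Theorem~\ref{thm:stab} we may at any moment replace~\(E\) by~\(T \oplus E\) and~\(\theta\) by~\(\sigma_T \circ \theta\).

The holomorphic family defined by~\(\theta\) has the same topological class as a constant family.
By injectivity in Proposition~\ref{prop:k-theory} and Lemma~\ref{lem:complement},
after adding a constant summand it is concordant to a constant family.
So it extends to a holomorphic family over~\(D^{q+1}\).
Trivialize this family smoothly and compare with the given trivialization over~\(S^q\).
We obtain a map~\(g \colon S^q \to \cG(E)\) such that~\(g^{-1} \cdot \theta\) extends to~\(D^{q+1}\). Hence
\begin{equation*}
\theta \simeq g \cdot a \qquad \text{for some point~\(a \in \cA(E)\).}
\end{equation*}

Next, glue two copies of the constant family~\(E \times D^{q+1}\) along~\(S^q\) by means of~\(g\).
This gives a smooth family over~\(S^{q+1}\).
By~\eqref{eq:stable-structure}, after adding one more constant summand, on which~\(g\) acts as the identity, this family can be made holomorphic.
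This means that there are maps~\(b_\pm \colon D^{q+1} \to \cA(E)\) with~\(g \cdot b_+ = b_-\) on~\(S^q\).
So for the point~\(b = b_+(0)\) the map~\(g \cdot b\) is homotopic to a constant map.

The maps~\(\id \oplus g\) and~\(g \oplus \id\) from~\(S^q\) to~\(\cG(E \oplus E)\) are homotopic, by conjugation with rotations of the two summands.
Therefore
\begin{equation*}
b \oplus \theta
\simeq (\id \oplus g) \cdot (b \oplus a)
\simeq (g \oplus \id) \cdot (b \oplus a)
= (g \cdot b) \oplus a,
\end{equation*}
and the last map is homotopic to a constant one.
Applying Theorem~\ref{thm:stab} to the holomorphic bundle~\(T = (E,b)\), we conclude that the same is true for~\(\theta\).
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:stack}}]
The space~\(\Bun_E(X)\) is fibered over the classifying space~\(\mathrm{B}\cG(E)\) with fiber~\(\cA(E)\),
so by Theorem~\ref{thm:main} the projection is a weak equivalence.
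By~\cite[Proposition~2.4]{AB} the universal bundle identifies~\(\mathrm{B}\cG(E)\) with~\(\Map_E(X,\BU(r))\).

The Chern classes give a rational equivalence of~\(\BU(r)\) with the product of the Eilenberg--MacLane spaces~\(\mathrm{K}(\QQ,2i)\), \(1 \le i \le r\).
It induces a rational equivalence on components of the spaces of maps from the finite complex~\(X\).
By Thom's description of spaces of maps to Eilenberg--MacLane spaces, see~\cite[\S2]{AB}, we get a rational equivalence
\begin{equation*}
\Map_E(X,\BU(r)) \to \prod_{i=1}^r \ \prod_{j < 2i} \mathrm{K}\big( H^j(X,\QQ),\, 2i-j \big),
\end{equation*}
whose components are the K\"unneth components of the classes~\(c_i(\mathbb{E})\).
This gives the description of the cohomology.
\end{proof}

\begin{remark}
Some assumption on~\(X\) is necessary in Theorem~\ref{thm:main}.
For instance, if~\(H^2(X,\cO) \ne 0\), then in every rank there are bundles~\(E\) whose first Chern class is not of type~\((1,1)\),
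and for them~\(\cA(E)\) is empty.
Condition~\eqref{eq:diagonal} enters the proof only through Proposition~\ref{prop:k-theory} for a point and for spheres.
\end{remark}

\end{document}
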